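# Discriminant of theta divisors and theta constants

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove, in every genus $g>1$, Yoshikawa's conjecture that the Siegel cusp form representing the analytic torsion of theta divisors is proportional to an integral polynomial in theta constants. We also normalize this form by one Fourier coefficient and determine the constant in the torsion formula.

## 1. Introduction

Three classical facts make Jacobi's $\Delta$-function explicit. Its $q$-expansion is integral with leading coefficient $1$. The form $2^8\Delta$ is the eighth power of the product of the even theta constants. Its norm gives the analytic torsion of an elliptic curve, with a known constant. We prove analogues of all three for the discriminant of theta divisors.

Let $\mathfrak S_g$ be the Siegel upper half space of genus $g>1$. Write $Y=\operatorname{Im}\tau$ and $S[v]={}^tvSv$, and put
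$$\theta_{a,b}(z,\tau)=\sum_{n\in a+\mathbb Z^g}\exp(\pi i\tau[n]+2\pi i\,{}^tn(z+b)),\qquad\theta=\theta_{0,0}.$$
A characteristic $m=(a,b)\in\{0,\frac12\}^{2g}$ has the parity of $4\,{}^tab$. The theta constants are $\vartheta_m=\theta_m(0,\tau)$ for even $m$.

Let $\Lambda=\mathbb Z^g+\tau\mathbb Z^g$. Give $\Theta_\tau=\{\theta=0\}\subset A_\tau=\mathbb C^g/\Lambda$ the metric induced by ${}^tdz\,Y^{-1}d\bar z$. When $\Theta_\tau$ is smooth, its analytic torsion is $\tau(\Theta_\tau)=\prod_q(\det\square^{0,q})^{(-1)^qq}$. We follow the normalization of [G-S], in which $\square=-\sum h^{i\bar j}\partial_i\bar\partial_j$ for a flat metric $h$. Yoshikawa [Y] proved that
$$\tau(\Theta_\tau)=\|\Delta_g(\tau)\|^{\frac{(-1)^{g+1}2}{(g+1)!}}.\tag{1.1}$$
Here $\Delta_g$ is a cusp form of weight $k_g=(g+3)g!/2$, with a character if $g=2$, and $\|\Delta_g\|^2=(\det Y)^{k_g}|\Delta_g|^2$. Its divisor is the Andreotti–Mayer divisor $N_g$, and its order at the boundary is $o_g=(g+1)!/12$. Rescaling $\square$ changes $\Delta_g$ only by a constant.

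Let $T_g$ be the matrix of the quadratic form $o_g\sum_{i\le j}x_ix_j$, and let $H_j=1+\frac12+\dots+\frac1j$.

**Main Theorem (Theorems 5.2, 6.1, 7.1).** *Let $g>1$. The coefficient of $e^{2\pi i\operatorname{Tr}T_g\tau}$ in $\Delta_g$ is nonzero. Let $F_g$ be the multiple of $\Delta_g$ for which it equals $1$.*

1. *A positive integer multiple of $F_g$ belongs to the ring $\mathbb Z[\vartheta_m\vartheta_n]$.*
2. *All Fourier coefficients of $F_g$ are integers.*
3. *If $\Theta_\tau$ is smooth, then*
$$(-1)^{g+1}\log\tau(\Theta_\tau)=\frac{\log\|F_g(\tau)\|^2}{(g+1)!}+\kappa_g,\tag{1.2}$$
*where*
$$\begin{aligned}\kappa_g={}&\frac{g(g+3)}{g+1}\log2+\frac{g-1}{g+1}\log\pi+\sum_{j=1}^g(-1)^j\binom gj\log j+\rho_g,\\ \rho_g={}&\frac1{g+1}\sum_{j=1}^{g-1}H_j+2\sum_{\substack{0<j<g\\ j\ \mathrm{odd}}}\binom gj\bigl(\zeta'(-j)+H_j\zeta(-j)\bigr).\end{aligned}$$

Parts (1) and (2) prove Conjecture 6.1 of [Y]. We also answer a question from the introduction of [Y]: for $g\ge3$, $\Delta_g$ is not a Hecke eigenform (Corollary 6.1).

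The conjecture was known for $g\le4$. The closest general result is due to Maillot and Rössler [M-R]. Using arithmetic Riemann–Roch, they expressed an unspecified power of the torsion through a modular form for $\Gamma_g(1,2)$ defined over $\mathbb Q$. The term $\rho_g$ is theirs, and Section 7 follows their computation. Integral formulas for the discriminant appear in [Y] and [K-SM].

The main difficulty is (1). By Igusa's theorem, $\Delta_g$ lies in the normalization of $\mathbb C[\vartheta_m\vartheta_n]$, but the ring of theta constants is not normal in general (see [F-SM]). We bound the rate at which the differentials of Riemann's quartic relations degenerate at the boundary (Section 4). We then show that $\Delta_g$ decays fast enough to extend to the ambient projective space (Section 5). This proves that the polynomial exists. It does not exhibit the polynomial or bound the multiplier in (1).

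## 2. Siegel Modular Forms and Theta Constants

This section lists the known results that we use. Put $\Gamma_g=Sp(2g;\mathbb Z)$. Let $r=2^{g-1}(2^g+1)$ be the number of even characteristics, and put $\vartheta=(\vartheta_m)\in\mathbb C^r$ and $\chi_g=\prod\vartheta_m$. Each $\vartheta_m$ has integral Fourier coefficients.

For a modular form $\phi=\sum a(T)e^{2\pi i\operatorname{Tr}T\tau}$, let $\operatorname{ord}\phi$ be the least $T_{gg}$ with $a(T)\neq0$. By $GL(g,\mathbb Z)$-symmetry, one may replace $T_{gg}$ by $T[v]$ for any primitive $v\in\mathbb Z^g$. For $g\ge3$, $\chi_g$ is a modular form for $\Gamma_g$ of weight $r/2$ and order $2^{2g-5}$.

**Theorem 2.1 ([M2], [D], [I2]; see [Y]).** *We have $\operatorname{ord}\Delta_g=o_g$ and $\Delta_g=\chi_gJ_g^2$, where $J_g$ is a modular form. In $\Gamma_g\backslash\mathfrak S_g$, the zero locus of $\chi_g$ is irreducible, and so is that of $J_g$ for $g\geq 4$. The forms $J_2,J_3$ are constant, and $J_4$ is proportional to $16\sum\vartheta_m^{16}-(\sum\vartheta_m^8)^2$.*

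**Theorem 2.2 ([I1, Chap. V]).** *The map $\vartheta$ identifies $\Gamma_g(4,8)\backslash\mathfrak S_g$ with a Zariski open subset of a projective variety $X_0\subset\mathbb P^{r-1}$. A modular form of weight $k$ is a quotient of two homogeneous polynomials in $\vartheta$ whose degrees differ by $2k$. For $\gamma\in\Gamma_g$, the vector $\det(C\tau+D)^{-1/2}\vartheta(\gamma\tau)$ is the image of $\vartheta(\tau)$ under a constant unitary matrix.*

**Theorem 2.3 ([F-C, Chap. III–V]).** *The moduli stack $\mathcal A_g$ of principally polarized Abelian varieties is smooth over $\mathbb Z$, with geometrically irreducible fibers. Identify a form $\phi$ of weight $k$ with the section $\phi\cdot((2\pi i)^gdz_1\wedge\dots\wedge dz_g)^k$ of $\omega^k$, where $\omega$ is the Hodge line bundle. Then $\operatorname{Aut}(\mathbb C)$ acts through the Fourier coefficients.*

*If these are integers, $\phi$ extends over $\mathcal A_g$, and it vanishes identically modulo $p$ only if $p$ divides all of them. Its value at an Abelian variety given by multiplicative periods over a complete discretely valued field is obtained by substituting the periods in its Fourier series.*

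Let $f(z)=(\theta_{a,0}(2z,2\tau))_{a\in\{0,1/2\}^g}$. This is an even function with values in $U=\mathbb C^{2^g}$. The addition formula reads
$$\theta_m(z+w)\theta_m(z-w)=B_m(f(z),f(w)).\tag{2.1}$$
The $B_m$ are nondegenerate bilinear forms independent of $\tau$. Those with $m$ even form a basis of the symmetric forms, and those with $m$ odd a basis of the alternating forms. Hence there is a constant basis $(e_m)$ of $\bigwedge^2U$ such that
$$f(z)\wedge f(w)=\sum_{m\text{ odd}}\omega_m(z,w)\,e_m,\qquad\omega_m(z,w)=\theta_m(z-w)\theta_m(z+w).\tag{2.2}$$

## 3. Theta Functions on the Fundamental Domain

In Sections 3 and 4, $\tau$ lies in Siegel's fundamental domain $\mathcal F$. There $\operatorname{Re}\tau$ is bounded, $Y_{ii}\ge\sqrt3/2$, $|Y_{ij}|\le Y_{ii}$, and $Y\ge c_0\operatorname{diag}(Y_{ii})$ for some $c_0=c_0(g)>0$. Put
$$d(z)=\min_{n\in\mathbb Z^g}Y[Y^{-1}\operatorname{Im}z+n],\qquad\mu(Y)=\max_zd(z),\qquad E=e^{\pi\mu(Y)}.$$
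We write $P\lesssim Q$, or $P=O(Q)$, if $|P|\le C(\operatorname{Tr}Y)^CQ$ with $C$ depending only on $g$. Since $\mu(Y)\ge c_0\operatorname{Tr}Y/4$, any positive power of $E$ absorbs such factors.

For a unitary character $\xi$ of $\mathbb Z^{2g}$, let $V_{n,\xi}$ be the space of entire functions with
$$s(z+j+\tau l)=\xi(j,l)\exp(-\pi in\tau[l]-2\pi in\,{}^tlz)\,s(z).$$
We call $n$ the level; only $n\le16$ occurs. Thus $V_n=V_{n,1}=H^0(A_\tau,L^n)$, where $L=\mathcal O(\Theta_\tau)$. Put
$$\|s\|_z=|s(z)|e^{-\pi nY^{-1}[\operatorname{Im}z]},\qquad\|s\|=\max_z\|s\|_z.$$

The standard basis of $V_{n,\xi}$ consists of $n^g$ functions $\theta_{a,b}(nz,n\tau)$ with disjoint sets of Fourier frequencies. At $v=Y^{-1}\operatorname{Im}z$, the terms of such a series have norms $e^{-\pi nY[j+v]}$, $j\in a+\mathbb Z^g$. Their sum is bounded, and one of them equals $1$ when $v=-a$. Hence $\|s\|$ is uniformly equivalent to the Euclidean norm of the coordinates of $s$. The same holds for tensor products of these spaces.

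For $p=\tau a+b$ with $a,b\in\mathbb R^g$, and $s$ of level $n$, put
$$(t_ps)(z)=\exp(\pi in\tau[a]+2\pi in\,{}^ta(z+b))\,s(z+p).$$
This operator respects products and satisfies $\|t_ps\|_z=\|s\|_{z+p}$. It multiplies $\xi(j,l)$ by $\exp(2\pi in({}^taj-{}^tbl))$. On functions of $(z,w)$ we let it act in both variables. For $u,v$ of equal level,
$$t_p\bigl(v(2z)\bigr)=(t_{2p}v)(2z),\qquad t_p\bigl(u(z-w)v(z+w)\bigr)=u(z-w)\,(t_{2p}v)(z+w).\tag{3.1}$$

**Proposition 3.1.** *For each $\eta>0$ there is $c_\eta>0$ such that, for all $\tau\in\mathcal F$ and $z\in\mathbb C^g$, the set of $u\in\mathbb R^g/\mathbb Z^g$ with $\|\theta\|_{z+u}<c_\eta e^{-\pi d(z)}$ has measure less than $\eta$.*

*Proof.* Put $v=Y^{-1}\operatorname{Im}z$. After a lattice translation, $d(z)=Y[v]$, so $h(n)=Y[n+v]-Y[v]\ge0$ on $\mathbb Z^g$. Then
$$e^{\pi d(z)}\|\theta\|_{z+u}=\Bigl|\sum_n a_ne^{2\pi i\,{}^tnu}\Bigr|,\qquad|a_n|=e^{-\pi h(n)}.$$
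The matrix $M=\operatorname{diag}(Y_{ii})^{-1}Y$ is bounded and has determinant at least $c_0^g$, so its inverse is bounded. In the identity $h(n)=h(l)+h(n-l)+2\,{}^tlY(n-l)$, take for $l$ plus or minus the $j$-th unit vector. This gives $h(n)\ge2Y_{jj}(|(Mn)_j|-1)$ for every $j$. Hence $h(n)\ge c_1|n|-C$ with uniform constants $c_1,C>0$.

The series with $|a_0|=1$ and $|a_n|\le e^{\pi C-\pi c_1|n|}$ form a compact set for uniform convergence. Each is a nonzero real analytic function, so its zero set has measure zero. The assertion follows by compactness. ∎

**Proposition 3.2.**

1. *$\|f\|_z\gtrsim E^{-1/2}$ for all $z$, and $|\vartheta|\gtrsim1$.*
2. *Every $h\in V_{10,\xi}$ satisfies $\|h\|\lesssim E\max_{p\in\frac14\Lambda}\|h\|_p$.*

*Proof.* (1) Choose $a\in\frac12\mathbb Z^g$ with $Y[Y^{-1}\operatorname{Im}z-a]\le\mu/4$. Then $d(z\pm\tau a)\le\mu/4$. By Proposition 3.1 there is $w\in\tau a+\mathbb R^g$ with $\|\theta\|_{z\pm w}\gtrsim E^{-1/4}$ for both signs. Now apply (2.1) with $m=0$. For $z=0$ we can take $a=0$, which gives $|f(0)|\gtrsim1$. Then $|\vartheta|\gtrsim1$ by (2.1).

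(2) Write $\xi(j,l)=\exp 2\pi i({}^ta_0j-{}^tb_0l)$. Let $\|h\|=\|h\|_{z_0}$, and choose $a'\in\mathbb R^g$ with $z_0+\tau a'$ real. For $b'\in[0,2]^g$, the function $s=h\,\theta_{a',b'}^6$ has level $16$. Consider the $16^g$ functions
$$\theta_{a,b}(4z),\qquad(a,b)\in\tfrac14(a_0+6a',\,b_0+6b')+\tfrac14\{0,1,2,3\}^{2g}.$$
They lie in the same space as $s$, and transform by distinct characters under the $t_p$, $p\in\frac14\Lambda$. So they form a basis, and $s=\sum c_{a,b}\theta_{a,b}(4z)$. Fourier inversion on $\frac14\Lambda/\Lambda$ gives
$$|c_{a,b}|\,\|\theta\|_{\tau a+b}=|c_{a,b}\theta_{a,b}(0)|\le\max_p\|s\|_p\lesssim\max_p\|h\|_p.$$
By Proposition 3.1 we can choose $b'$ so that all $\|\theta\|_{\tau a+b}\gtrsim E^{-1}$ and also $\|\theta_{a',b'}\|_{z_0}\gtrsim1$. Then $\|h\|\lesssim\|s\|\lesssim E\max_p\|h\|_p$. ∎

For $\lambda=(\lambda_m)_{m\text{ odd}}$, put $W_\lambda(z)=\sum\lambda_m\theta_m(2z)e_m$. Let $G$ be the space of vectors $\lambda(v)=(\partial_v\theta_m(0))_m$, $v\in\mathbb C^g$. Differentiating (2.2) gives $W_{\lambda(v)}=\partial_vf\wedge f$. Thus $f\wedge W_\lambda=0$ for $\lambda\in G$. We prove a quantitative converse by the Koszul method of Hörmander [H].

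**Proposition 3.3.** $\operatorname{dist}(\lambda,G)\lesssim E^{5/2}\|f\wedge W_\lambda\|$.

*Proof.* Put $W=W_\lambda$ and $\delta=E^{5/2}\|f\wedge W\|$. Consider smooth $(0,q)$-forms on $A_\tau$ with values in $\bigwedge^jU\otimes L^{2j}$, with total differential $D=f\wedge+\,\bar\partial$ and the usual sign rule. Let $\iota$ be contraction with $\bar f/\|f\|_z^2$. Then $D\iota+\iota D=1+\beta$, where $\beta=\bar\partial\iota+\iota\bar\partial$ is a tensor which lowers $j$ by one and commutes with $D$. Therefore $H=\iota(1+\beta)^{-1}$ satisfies $DH+HD=1$.

Cauchy's estimate bounds the covariant derivative $\nabla f$. So Proposition 3.2 (1) gives $|\iota|\lesssim E^{1/2}$ and $|\beta|\lesssim E$. Since $DW=f\wedge W$ has $j=3$,
$$W-DHW=\iota(1-\beta+\beta^2)(f\wedge W)=O(\delta).$$
Write $HW=\psi+\eta$, where $\psi$ is a section of $U\otimes L^2$ and $\eta$ is a scalar $(0,1)$-form. Then
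$$W-f\wedge\psi=O(\delta),\qquad\bar\partial\psi-\eta\wedge f=O(\delta),\qquad\bar\partial\eta=O(\delta).$$

The remaining estimates are in the $L^2$-norm of the flat metric. The first positive eigenvalue of $A_\tau$ is $\gtrsim1$. Hence $\eta=\eta_0+\bar\partial\varphi+O(\delta)$ with $\eta_0$ constant. The curvature of $L^2$ is constant and nondegenerate, so $\bar\partial\nabla_vf=\eta_0\wedge f$ for some $v\in\mathbb C^g$. Thus $\bar\partial(\psi-\varphi f-\nabla_vf)=O(\delta)$.

That curvature is a fixed positive multiple of the Kähler form. The Kodaira–Hörmander estimate therefore gives $\psi_0\in U\otimes V_2$ with $\psi=\varphi f+\nabla_vf+\psi_0+O(\delta)$. Consequently
$$W_{\lambda+\lambda(v)}=f\wedge\psi_0+O(\delta).$$
The left side is odd in $z$, while $f\wedge\psi_0$ is even. So $W_{\lambda+\lambda(v)}=O(\delta)$. The functions $\theta_m(2z)$ are orthogonal of $L^2$-norm $\det(2Y)^{-1/4}$, and the assertion follows. ∎

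## 4. Differentials of Riemann's Relations

Let $R=(R_1,\dots,R_N)$ be an orthonormal basis, for a $U(r)$-invariant scalar product, of the quartic forms vanishing on $X_0$. Let $\mathbb T_\tau\subset\mathbb C^r$ be the tangent space at $\vartheta(\tau)$ to the cone over $X_0$.

**Theorem 4.1.** *For $\tau\in\mathcal F$ and $x\in\mathbb C^r$,*
$$\operatorname{dist}(x,\mathbb T_\tau)\lesssim E^{11/2}\,|dR_{\vartheta(\tau)}(x)|.$$

The idea of testing syzygies on torsion points, used in Step 3 below, comes from Mumford [M1].

*Proof.* The $4^g$ functions $\theta_m(2z)$ form a basis of $V_4$. Moreover, the map
$$\bigoplus_{\alpha^2=1}V_{2,\alpha}\otimes V_{2,\alpha}\longrightarrow V_4\otimes V_4,\qquad u\otimes v\mapsto u(z-w)v(z+w),\tag{4.1}$$
is injective, hence bijective. Rearranging the theta series as in (2.1) shows that both this basis and this map have matrices independent of $\tau$ in the standard bases. We identify the characters $\alpha$ with characteristics, so that $\theta_m\theta_n\in V_{2,m+n}$.

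Identify $x$ with the functional $\ell$ on $V_4$ which sends $\theta_m(2z)$ to $x_m$ for even $m$ and kills the odd functions. Then $\vartheta$ is evaluation at $0$. By the heat equation, $\mathbb T_\tau$ consists of the functionals $s\mapsto c\,s(0)+\sum c_{ij}\partial_i\partial_js(0)$. Put
$$\varepsilon=E\,|dR_\vartheta(x)|,\qquad\delta=E^{7/2}\varepsilon.$$
These numbers do not change if we subtract an element of $\mathbb T_\tau$ from $\ell$.

*Step 1. The relations.* Let $V^0_\alpha\subset V_{2,\alpha}$ be the space of even functions vanishing at $0$. Let $v_\alpha\in V_{2,\alpha}$ have least norm subject to $v_\alpha(0)=1$; we may take it even. Since $V_{2,\alpha}$ is a translate of $V_2$, Proposition 3.2 (1) and minimality give
$$\|v_\alpha\|\lesssim E^{1/2},\qquad|v(0)|\,\|v_\alpha\|\le\|v\|\quad(v\in V_{2,\alpha}).\tag{4.2}$$

For $u,v\in V_{2,\alpha}$, the expression $S_{u,v}=(\ell\otimes\ell)(u(z-w)v(z+w))$ is a quadratic form in $x$. At any point $\vartheta(\tau')$ its value is $u'(0)v'(0)$, where $u',v'$ are the functions for $\tau'$ with the same coordinates as $u,v$. Therefore the quartic
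$$S_{u,v}S_{v_\alpha,v_\alpha}-S_{u,v_\alpha}S_{v_\alpha,v}$$
vanishes on $X_0$. Its norm is $\lesssim E\|u\|\|v\|$. If $u\in V_\alpha^0$ and $v(0)=0$, its derivative at $\vartheta$ in the direction $x$ is $2\ell(uv)$. Applying this to $v-v(0)v_\alpha$, we get
$$\ell(uv)=\ell(uv_\alpha)\,v(0)+O(\varepsilon\|u\|\|v\|)\qquad(u\in V^0_\alpha,\ v\in V_{2,\alpha}).\tag{4.3}$$

*Step 2. A linear map on quadrics.* Let $I$ be the image of $\bigoplus V^0_\alpha\otimes V_{2,\alpha}$ under (4.1). Define a linear map $\nu:I\to V_8$ by
$$\nu\bigl(u(z-w)v(z+w)\bigr)=\ell(uv_\alpha)\,v(2z).$$
By (3.1), $\nu$ commutes with $t_p$ for $p\in\frac14\Lambda$. By (4.3),
$$\nu(q)(0)=\ell(q(\cdot,0))+O(\varepsilon\|q\|)\qquad(q\in I).\tag{4.4}$$

*Step 3. Syzygies.* For odd $m,n$, put $\beta_{mn}=\ell(\theta_m\theta_nv_{m+n})$. Fix $n$, and let $\lambda=(\beta_{mn})_m$. For any $y\in\mathbb C^g$, put
$$q_m=t_y\omega_m\cdot t_{-y}\omega_n,\qquad s_m=t_yf\wedge e_m.$$
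By (3.1), $q_m=(\theta_m\theta_n)(z-w)\cdot(t_{2y}\theta_m\,t_{-2y}\theta_n)(z+w)$. So $q_m\in I$, and
$$h:=\sum_m\nu(q_m)s_m=t_y(f\wedge W_\lambda)\cdot t_{-y}\bigl(\theta_n(2z)\bigr).\tag{4.5}$$
The components of $h$ have level $10$.

By (2.2), $\sum_mq_m(z,w)s_m(w)=0$. Thus (4.4) gives $h(0)=O(\varepsilon)$. The same argument applied to $t_pq_m$ and $t_ps_m$ gives $\|h\|_p\lesssim\varepsilon$ for all $p\in\frac14\Lambda$. Hence $\|h\|\lesssim E\varepsilon$ by Proposition 3.2 (2).

By (4.5), $\|h\|_z=\|f\wedge W_\lambda\|_{z+y}\|\theta_n\|_{2z-2y}$. Since $z$ and $y$ are arbitrary, $\|f\wedge W_\lambda\|\lesssim E\varepsilon$. Proposition 3.3 now shows that every column of the symmetric matrix $\beta=(\beta_{mn})$ is within $O(\delta)$ of $G$.

*Step 4. Subtracting a second order operator.* Let $\Pi$ be the orthogonal projection onto $G$. Then $\beta-\Pi\beta\,{}^t\Pi=O(\delta)$. The matrix $\Pi\beta\,{}^t\Pi$ is symmetric with columns in $G$. So its entries are $\sum c_{ij}\partial_i\theta_m(0)\partial_j\theta_n(0)$ for some symmetric $(c_{ij})$. After subtracting $\frac12\sum c_{ij}\partial_i\partial_j|_0$ from $\ell$, we have $\beta_{mn}=O(\delta)$.

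Let $u\in V_\alpha^0$, and choose $p\in\frac14\Lambda$ with $V_{2,\alpha}=t_pV_2$. The $t_p\omega_m$ form a basis of $\bigwedge^2V_{2,\alpha}$, so
$$u(z)v_\alpha(w)-v_\alpha(z)u(w)=\sum_{m\text{ odd}}c_m\,\theta_m(z-w)\theta_{m+\alpha}(z+w),\qquad|c_m|\lesssim\|u\|\|v_\alpha\|.$$
Set $w=0$ and take even parts. This gives $u=\sum c_m\theta_m\theta_{m+\alpha}$, summed over those $m$ for which $m$ and $m+\alpha$ are both odd. Thus $|\ell(uv_\alpha)|\lesssim\delta\|u\|\|v_\alpha\|$. By (4.2) and (4.3),
$$|\ell(uv)|\lesssim\delta\|u\|\|v\|\qquad(u\in V^0_\alpha,\ v\in V_{2,\alpha}).\tag{4.6}$$

*Step 5. Conclusion.* Put $b_\alpha=\ell(v_\alpha^2)$. Subtract a multiple of $\vartheta$ from $\ell$ so that $b_0=0$; this preserves (4.6). By (4.2), $|b_\alpha|\lesssim E|x|$. For even $u,v\in V_{2,\alpha}$, apply (4.6) to $u-u(0)v_\alpha$ and to $v-v(0)v_\alpha$. We obtain
$$\ell(uv)=b_\alpha u(0)v(0)+O(\delta\|u\|\|v\|).$$

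For even $m,n$, the function $\theta_m(2z)\theta_n(2w)+\theta_n(2z)\theta_m(2w)$ comes from the summand $\alpha=m+n$ of (4.1), with both factors even. Setting $w=0$ and applying $\ell$ gives
$$x_m\vartheta_n+x_n\vartheta_m=2b_{m+n}\vartheta_m\vartheta_n+O(\delta).\tag{4.7}$$
In particular $x_m\vartheta_m=O(\delta)$ for every $m$.

Choose $n$ with $|\vartheta_n|\gtrsim1$, so that $x_n=O(\delta)$. Choose $m$ with $|x_m|$ maximal. Then (4.7) gives $|x_m|\lesssim E|x||\vartheta_m|+\delta$. Hence $|x|\lesssim E|x_m\vartheta_m|+\delta\lesssim E\delta$, which is the assertion. ∎

## 5. Cusp Forms and Polynomials in Theta Constants

Put $c=c(g)=2^g-1-g(g+1)/2$ and $\alpha_g=(2/3)^{\lfloor g/2\rfloor}$.

**Theorem 5.1.** *Let $g\ge3$, and let $\phi$ be a modular form of weight $k$ for $\Gamma_g$. Suppose that*
$$2k+2^g>4c,\qquad16\,\alpha_g\operatorname{ord}\phi>11c.\tag{5.1}$$
*Then $\chi_g\phi\in\mathbb C[\vartheta_m\vartheta_n]$.*

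**Theorem 5.2.** *For every $g>1$, $\Delta_g\in\mathbb C[\vartheta_m\vartheta_n]$.*

We first compare the decay of $\phi$ with $E$, by a transference argument of the kind used in [L-L-S].

**Proposition 5.1.** *If $0<a<8\alpha_g\operatorname{ord}\phi$, then $E^a|\phi|$ is bounded on $\mathcal F$.*

*Proof.* Let $T$ occur in the Fourier series of $\phi$. It is positive definite, with minimum at least $\operatorname{ord}\phi$ on $\mathbb Z^g\setminus\{0\}$. We claim that for every $Y>0$,
$$\operatorname{Tr}TY\ge4\alpha_g\,\mu(Y)\operatorname{ord}\phi.\tag{5.2}$$
Since $\mu$ is $GL(g,\mathbb Z)$-invariant, we may assume that $T$ is reduced in the sense of Korkine and Zolotareff [K-Z]. Let $\epsilon_i$ be the unit vectors. Then $T=\sum d_i\,b_i{}^tb_i$, where $b_i\in\epsilon_i+\sum_{j>i}\mathbb R\epsilon_j$, $d_1$ is the minimum of $T$, and
$$d_{i+1}\ge\tfrac34d_i,\qquad d_{i+2}\ge\tfrac23d_i.$$
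So $d_i\ge\alpha_g\operatorname{ord}\phi$ for all $i$.

Let $\epsilon_i^*$ be the component of $\epsilon_i$ which is $Y$-orthogonal to $\epsilon_{i+1},\dots,\epsilon_g$. Rounding one coordinate at a time gives $4\mu(Y)\le\sum Y[\epsilon_i^*]\le\sum Y[b_i]$. As $\operatorname{Tr}TY=\sum d_iY[b_i]$, (5.2) follows.

For small $\eta>0$ we conclude that $E^a|\phi|\le\sum|a(T)|e^{-2\pi\eta\operatorname{Tr}TY}$. This sum is bounded on $\mathcal F$. ∎

### Proof of Theorem 5.1

We use a vanishing argument of the type introduced in [B-E-L], with an integrability condition as in the Ohsawa–Takegoshi theorem. It is carried out on an auxiliary complete intersection, in which the modular variety has codimension only $c$.

*Step 1. The complete intersection.* In the projective space with coordinates $(x,y)\in\mathbb C^r\oplus U$, let $Z$ be defined by the $r$ quadrics
$$Q_m=x_m^2-B_m(y,y).$$
The projection $Z\to\mathbb P^{2^g-1}$ is finite, so $Z$ is a complete intersection and $K_Z=\mathcal O_Z(r-2^g)$. It is smooth above every point lying on at most one of the distinct smooth quadrics $B_m(y,y)=0$. Hence $Z$ is normal by Serre's criterion. Being connected, it is irreducible.

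On the cone over $Z$, the vector $x$ determines $y$ up to sign, and $|x|$ and $|y|$ are comparable. Let $X\subset Z$ be the Zariski closure of the set of points $(\vartheta(\tau):f(0,\tau))$.

This set is stable under $y\mapsto-y$. Indeed, let $\left(\begin{smallmatrix}13&8\\8&5\end{smallmatrix}\right)$ act on the first coordinate. This element lies in $\Gamma_g(4,8)$, so it fixes $\vartheta/\vartheta_0$ and multiplies $f(0)/\vartheta_0$ by a constant sign. On diagonal $\tau$, the transformation law of $\theta(0,2\tau)/\theta(0,\tau)$ in genus one shows that this sign is the Legendre symbol $\left(\frac25\right)=-1$.

So the set is the full inverse image of the open subset of $X_0$ in Theorem 2.2. In particular, $X$ is irreducible of codimension $c$ in $Z$. The points with $\chi_g(\tau)\ne0$ form a Zariski open subset $X^\circ\subset X$, along which $X$ and $Z$ are smooth.

*Step 2. A pointwise bound.* By Theorem 2.2, $s=\chi_g\phi$ is a rational section of $\mathcal O_X(2k+r)$. Represent $P\in X^\circ$ by a unit vector $(x,y)$. Let $\sigma(P)$ be the least singular value of $dR$ on the normal space of $X$ in $Z$ at $P$. We claim that, with $C$ independent of $P$,
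$$\sigma(P)>0,\qquad|s(P)|\le C\,\sigma(P)^c\prod_m|x_m|.\tag{5.3}$$

A tangent vector to the cone over $Z$ satisfies $x_m\dot x_m=B_m(y,\dot y)$ for all even $m$. Hence $|\dot y|\le C|\dot x|$. So the projection $(\dot x,\dot y)\mapsto\dot x$ is injective with bounded distortion. It maps the tangent space of the cone over $X$ onto that of the cone over $X_0$.

Let $\tau\in\mathcal F$ be $\Gamma_g$-equivalent to a point above $P$. Since $\Gamma_g$ acts unitarily on $x$, Theorem 4.1 gives $\sigma(P)\gtrsim E(\tau)^{-11/2}$. The function $|\phi|/|\vartheta|^{2k}$ is $\Gamma_g$-invariant, so
$$|s(P)|\le\frac{|\phi(\tau)|}{|\vartheta(\tau)|^{2k}}\prod_m|x_m|.$$
By (5.1), Proposition 5.1 applies with some $a>11c/2$. Together with $|\vartheta(\tau)|\gtrsim1$, this proves (5.3).

*Step 3. Vanishing.* Since $\sigma>0$, the $R_j$ generate the ideal of $X$ in $Z$ near $X^\circ$. Take a log resolution $\varpi:\tilde Z\to Z$ of the ideal $(R_1,\dots,R_N)$ which is the blow-up of $X$ near the generic point of $X$. Write the inverse image of this ideal as $\mathcal O(-D)$. Then $\varpi^*\mathcal O(4)(-D)$ is globally generated.

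Let $S$ be the component of $D$ dominating $X$. It has multiplicity $1$ in $D$, and multiplicity $c-1$ in the exceptional divisor $K_{\tilde Z/Z}$. Thus
$$D'=K_{\tilde Z/Z}-cD+S$$
does not contain $S$, and its positive part is exceptional. Put
$$\mathcal M=\varpi^*\mathcal O(2k+2^g)(-cD),\qquad\mathcal L=K_{\tilde Z}(S)\otimes\mathcal M=\varpi^*\mathcal O(2k+r)(D').$$
By (5.1), $\mathcal M$ is nef and big. The Kawamata–Viehweg theorem gives $H^1(\tilde Z,\mathcal L(-S))=0$. So every section of $\mathcal L|_S=K_S\otimes\mathcal M$ extends to $\tilde Z$.

*Step 4. Integrability.* The pull-back $\varpi^*s$ is a rational section of $K_S\otimes\mathcal M$. To prove it regular, it suffices to prove it square integrable. We use the smooth metric on $\mathcal M$ obtained by dividing the Fubini–Study metric by $|R|^{2c}$.

Let $P\in X^\circ$ be general, and work in an affine chart in which its coordinates have modulus at most $1$. Choose coordinates $(t,w)$ on $Z$, orthonormal at $P$, with $X=\{w=0\}$. The Poincaré residue generator of $K_Z$ is $\psi\,dt\wedge dw$, where
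$$|\psi(P)|=\Bigl|\bigwedge_m dQ_m\Bigr|^{-1}\le C\prod_m|x_m|^{-1}.$$
For the inequality, note that on the cone $\bigwedge dQ_m$ has the coefficient $\prod 2x_m$. Each $dQ_m$ kills the Euler vector, so passing to the chart changes the norm only by a bounded factor.

Write $R=Aw+O(|w|^2)$, and $w=w_1(1,w')$ on the blow-up. The integral of $|\varpi^*s|^2$ over the fiber $\mathbb P^{c-1}$ above $P$ is at most
$$C|s\psi|^2\int_{\mathbb C^{c-1}}\frac{|dw'|^2}{|A(1,w')|^{2c}}=C'\frac{|s\psi|^2}{\det(A^*A)}\le C''\frac{|s(P)|^2}{\sigma(P)^{2c}\prod|x_m|^2}$$
times the volume element of $X$. This is bounded by (5.3), and $X$ has finite volume. Hence $\varpi^*s$ is regular.

*Step 5. Conclusion.* By Step 3, $\varpi^*s$ extends to a section of $\mathcal L$. Since $Z$ is normal and the positive part of $D'$ is exceptional, this gives a section of $\mathcal O_Z(2k+r)$ restricting to $s$. Since $Z$ is a complete intersection, that section is a homogeneous polynomial in $(x,y)$.

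Both $X$ and $s$ are invariant under $y\mapsto-y$, so we may take the polynomial even in $y$. On $Z$, each product $y_ay_b$ is a linear combination of the $x_m^2$. Therefore $\chi_g\phi$ is a homogeneous polynomial in $\vartheta$ of the even degree $2k+r$. ∎

### Proof of Theorem 5.2

For $g\le4$, use Theorem 2.1. For $g\ge5$, take $\phi=\Delta_g/\chi_g$. Then
$$2k=(g+3)g!-r,\qquad\operatorname{ord}\phi=\frac{(g+1)!}{12}-2^{2g-5}.$$

The first condition in (5.1) follows from $(g+3)g!>r+3\cdot2^g$. This reads $960>624$ for $g=5$, and follows for larger $g$ by induction.

For $g=5$ we have $c=16$ and $\operatorname{ord}\phi=28$. The second condition then reads $16\cdot\frac49\cdot28>176$, which is true. On passing from $g\geq5$ to $g+1$, the order is multiplied by at least $7$ and $\alpha_g$ by at least $\frac23$, while $c(g+1)=2c(g)+\binom g2\le3c(g)$. So (5.1) holds for all $g\ge5$. ∎

## 6. Degenerations and Fourier Coefficients

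**Theorem 6.1.** *There is a multiple $F_g$ of $\Delta_g$ in $\mathbb Q[\vartheta_m\vartheta_n]$ whose Fourier coefficients $a(T)$ are integers, with $a(T_g)=1$.*

Let $\mathcal U\subset\mathcal A_g$ be the open substack where the theta divisor is smooth. Introduce coordinates by
$$\tau[n]=\sum_{0\le i<j\le g}s_{ij}(n_i-n_j)^2,\qquad n_0=0,\qquad q_{ij}=e^{2\pi is_{ij}}.$$
Then $e^{2\pi i\operatorname{Tr}T\tau}=\prod q_{ij}^{T[\epsilon_i-\epsilon_j]}$, where $\epsilon_0=0$. The matrix $T_g$ corresponds to $\prod q_{ij}^{o_g}$. The next proof is the familiar smoothness argument for unimodular triangulations.

**Proposition 6.1.** *Let $K$ be a complete discretely valued field of any characteristic, and let $q_{ij}\in K$ satisfy $0<|q_{ij}|<1$. The principally polarized Abelian variety with these multiplicative periods has smooth theta divisor. In particular, $\mathcal U\to\operatorname{Spec}\mathbb Z$ is surjective.*

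*Proof.* On the uniformizing torus, a theta divisor is the zero locus of
$$\Psi(x)=\sum_{n\in\mathbb Z^g}a_nx^n,\qquad a_n=\prod_{i<j}q_{ij}^{(n_i-n_j)(n_i-n_j-1)/2}.$$
The valuation of $a_n$ extends to a convex piecewise affine function of $n\in\mathbb R^g$. Its domains of linearity are the chambers cut out by the hyperplanes $n_i-n_j\in\mathbb Z$, and these are unimodular simplices.

For $x\in(\bar K^\times)^g$, the largest terms $a_nx^n$ are therefore indexed by vertices of one such simplex. The corresponding vectors $(1,n)$ are linearly independent over the residue field. Hence
$$(\Psi,x_1\partial_1\Psi,\dots,x_g\partial_g\Psi)=\sum a_nx^n(1,n)\ne0.$$
For the last assertion, take $K=\mathbb F_p((t))$. ∎

### Proof of Theorem 6.1

For $g\ge3$, the group $\operatorname{Aut}(\mathbb C)$ preserves the locus of singular theta divisors and the zero locus of $\chi_g$. By Theorem 2.1 it preserves each component of $N_g$. Hence it preserves the line $\mathbb C\Delta_g$, by Koecher's principle. A multiple of $\Delta_g$ with one Fourier coefficient equal to $1$ therefore has rational coefficients. For $g=2$, use $\chi_2$.

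By Theorem 5.2, this multiple is a complex polynomial in the $\vartheta_m\vartheta_n$. Applying a $\mathbb Q$-linear projection $\mathbb C\to\mathbb Q$ to the coefficients of the polynomial, we may take them rational. In particular the Fourier coefficients have bounded denominators. Let $F_g$ be the multiple with coprime integral Fourier coefficients. It is unique up to sign.

By Gauss's lemma and Theorem 2.3, $F_g^2$ is a section of $\omega^{2k_g}$ over $\mathcal A_g$ which vanishes identically on no fiber. Its zero locus is thus the closure of its zero locus in characteristic zero. Consequently
$$F_g^2\ \text{ generates }\ \omega^{2k_g}\ \text{ on }\ \mathcal U.\tag{6.1}$$

Since $\operatorname{ord}F_g=o_g$, we can write $F_g^2=\Phi\prod q_{ij}^{2o_g}$. Here $\Phi\in\mathbb Z[[q_{ij}]]$ is divisible by no $q_{ij}$, and $\Phi(0)=a(T_g)^2$.

Suppose that a prime $p$ divides $\Phi(0)$. Then $\Phi$ has a prime factor $\Phi_1$ in the factorial ring $\mathbb Z_p[[q_{ij}]]$. The Noetherian local domain $\mathbb Z_p[[q_{ij}]]/(\Phi_1)$ is dominated by a complete discrete valuation ring. In that ring the $q_{ij}$ are nonzero elements of the maximal ideal, and $\Phi(q)=0$. This contradicts Proposition 6.1 and (6.1). Hence $a(T_g)=\pm1$, and we fix the sign. ∎

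**Corollary 6.1.** *For $g\ge3$, $\Delta_g$ is not an eigenform of the Hecke operator $T(2)$.*

*Proof.* In the standard formula for the $T$-th coefficient of $F_g|T(p)$, one term is $a(pT)$. The others are integers multiplied by $p^{j(k_g-g)+j(j-1)/2}$ with $1\le j\le g$. So that coefficient is congruent to $a(pT)$ modulo $p$.

For $g\ge3$, $o_g$ is even, so $T_g/2$ is half-integral. Thus $F_g|T(2)$ has an odd coefficient at $T_g/2$. But $a(T_g/2)=0$, because $\operatorname{ord}F_g=o_g$. ∎

## 7. An Explicit Formula for the Analytic Torsion

**Theorem 7.1.** *Formula (1.2) holds. Equivalently, $|\Delta_g|=e^{(g+1)!\,\kappa_g/2}\,|F_g|$.*

*Proof.* By (1.1), formula (1.2) holds with some constant. We compute it on one Abelian scheme whose theta divisor is smooth at every prime.

*Step 1. An integral point.* Rumely's theorem ([R], [MB]) states the following. An irreducible separated scheme of finite type, surjective over $\mathbb Z$ and with geometrically irreducible generic fiber, has a point over the ring of integers $O_K$ of some number field $K$. By Theorem 2.3 and Proposition 6.1, this applies to the scheme of linear rigidifications over $\mathcal U$, which is a quasi-projective $PGL$-torsor ([M3, Chap. 7]).

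After enlarging $K$, we obtain a principally polarized Abelian scheme $A$ over $O_K$ with a smooth relative theta divisor $\Theta$. Let $\bar V$ be its Lie algebra, with the metric $Y^{-1}$ at each complex embedding.

Write $\deg$ for $2/[K:\mathbb Q]$ times the arithmetic degree, and $\langle\cdot\rangle$ for the average over the embeddings of $K$. Put $v=\deg\bar V$. Since $\|dz_1\wedge\dots\wedge dz_g\|^2=\det Y$, (6.1) gives
$$v=2g\log2\pi+k_g^{-1}\langle\log\|F_g\|^2\rangle.\tag{7.1}$$
Let $\lambda$ be the determinant of the cohomology of $\mathcal O_\Theta$. By the definition of the Quillen metric,
$$\langle\log\tau(\Theta)\rangle=\deg\lambda_{L^2}-\deg\lambda_Q.\tag{7.2}$$

*Step 2. The $L^2$-metric.* We have $H^q(A,\mathcal O(-\Theta))=0$ for $q<g$, and $H^g(A,\mathcal O(-\Theta))\to H^g(A,\mathcal O)$ is an isomorphism. So the polarization gives isomorphisms over $O_K$
$$\textstyle\bigwedge^qV\cong H^q(A,\mathcal O)\cong H^q(\Theta,\mathcal O)\qquad(q<g).$$
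For $q=1$ the first map is, up to sign, contraction with $2\pi i\,c_1(L)$, where $c_1(L)=\frac i2\,{}^tdz\,Y^{-1}\wedge d\bar z$. It multiplies pointwise norms by $\pi$.

In [G-S], volumes are computed with $\omega_0=c_1(L)/\pi$. In dimension $n$, a $(0,q)$-form $\eta$ satisfies
$$|\eta|^2\,\frac{\omega_0^n}{n!}=C_q\,\eta\wedge\bar\eta\wedge\frac{\omega_0^{n-q}}{(n-q)!},$$
with $C_q$ independent of $n$. Now $\Theta$ is dual to $c_1(L)$, and $\int c_1(L)^g=g!$. Constant $(0,q)$-forms restrict to harmonic forms on $\Theta$. It follows that the $L^2$-metric on $H^q(\Theta,\mathcal O)$ is $(g-q)\pi^{2q-g+1}$ times the metric of $\bigwedge^q\bar V$. Therefore
$$\begin{aligned}\deg\lambda_{L^2}&=\sum_{q=0}^{g-1}(-1)^q\Bigl[\binom{g-1}{q-1}v-\binom gq\log\bigl((g-q)\pi^{2q-g+1}\bigr)\Bigr]\\&=(-1)^{g+1}\Bigl[v-(g+1)\log\pi+\sum_{j=1}^g(-1)^j\binom gj\log j\Bigr].\end{aligned}\tag{7.3}$$
(The multiplicities $\binom gq$ are the ranks of the $H^q$. They are absent from the corresponding lemma in the arXiv version of [M-R].)

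*Step 3. The Quillen metric.* This is the computation of [M-R, §2]. On the space $\mathbb P$ of hyperplanes of $V$, let $0\to\bar S\to\bar V\to\bar Q\to0$ be the universal sequence. Put $\hat x=\hat c_1(\bar Q)$ and $x=c_1(\bar Q)$. The Gauss map $\Theta\to\mathbb P$ has degree $g!$ and pulls $\bar S$ back to $\overline{T\Theta}$. The arithmetic Riemann–Roch theorem [G-S] gives
$$\frac{\deg\lambda_Q}{g!}=\deg\widehat{\mathrm{Td}}(\bar S)+\int_{\mathbb P^{g-1}}\frac{1-e^{-x}}x\sum_{j\text{ odd}}\bigl(2\zeta'(-j)+H_j\zeta(-j)\bigr)\frac{x^j}{j!}.$$
The Bott–Chern Todd class of the universal sequence is $\sum_{j\text{ odd}}H_j\zeta(-j)x^j/j!$ (see [T], [M-R]). Hence
$$\deg\widehat{\mathrm{Td}}(\bar S)=\deg\Bigl[\bigl(1+\tfrac12\hat c_1(\bar V)\bigr)\frac{1-e^{-\hat x}}{\hat x}\Bigr]+\int_{\mathbb P^{g-1}}\frac{1-e^{-x}}x\sum_{j\text{ odd}}H_j\zeta(-j)\frac{x^j}{j!}.$$
Using the formula $\deg\hat x^g=v+\sum_{j=1}^{g-1}H_j$ (see [M-R, §2]), we obtain
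$$\deg\lambda_Q=(-1)^{g+1}\Bigl[\frac{g-1}{2(g+1)}\,v-\rho_g\Bigr].\tag{7.4}$$

By (7.2)–(7.4),
$$(-1)^{g+1}\langle\log\tau(\Theta)\rangle=\frac{g+3}{2(g+1)}\,v-(g+1)\log\pi+\sum_{j=1}^g(-1)^j\binom gj\log j+\rho_g.$$
Substituting (7.1) shows that the constant is $\kappa_g$. ∎

**Remark 7.1.** For $g=2$ we have $F_2=\pm2^{-6}\chi_2$, so $|\Delta_2|=2^7\pi e^{12\zeta'(-1)}|\chi_2|$. The exponential factor agrees with [Y, Theorem 7.2], but the powers of $2$ and $\pi$ differ from those printed there. The degeneration argument of [Y, §7] gives our value when it is run, in the notation of that section, with
$$\|\sigma_{E_\tau}\|_Q^2=(2\pi)^{-2}|\Delta|^{-1/6},\qquad\|\sigma_\Theta\|_{L^2}^2=2\pi^{-3}\det Y,\qquad|\chi_2(\tau(t))|\sim\tfrac\pi2|t\,\chi_1^8|.$$
The first two are the norms in the normalization of [G-S]. The third follows from Jacobi's derivative formula.

**Remark 7.2.** For $g=3$ we get $|\Delta_3|=2^{90}3^{-12}\pi^6e^{3/2+72\zeta'(-1)}|F_3|$. Thus a rational power of $e$ occurs in addition to the quantities $\pi$ and $e^{\zeta'(-j)}$ anticipated in [Y, §6].
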